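\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Dist}{\mathcal L_{\mathrm{Dist}}}
\newcommand{\eps}{\varepsilon}

\title{Explicit Reed--Solomon and One-Point AG Codes\\ Approaching the Generalized Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed--Solomon codes with random evaluation points approach the generalized Singleton bound for list decoding. Finding explicit points that do so over a field of polynomial size has been an open problem, and we solve it. For every list size $L$, every $\eps>0$ and every fixed characteristic, we give $n$ explicit points in a field of size $n^{O_{L,\eps}(1)}$ on which the Reed--Solomon code of each rate $R$ is $\bigl(\frac{L}{L+1}(1-R-\eps),L\bigr)$ average weight list decodable. The points lie on a constant number of translates of a subfield. We also construct explicit one-point algebraic geometry (AG) codes with the same guarantee over fields of constant size.

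Behind both constructions is a deterministic threshold theorem for local coordinate-wise linear (LCL) properties. Our codes have the threshold rate of random linear codes, up to $\eps$ on either side, simultaneously for all profiles built from a bounded number of subspaces defined over the subfield. The proof starts from the specialization and dimension arguments of Yuan and Zhu for random AG codes and replaces the random sampling of places by Galois descent.

In particular, we obtain explicit Reed--Solomon codes with list size $\lfloor(1-R)/\eps\rfloor$ at radius $1-R-\eps$. In large characteristic, recent decoding algorithms find this list in polynomial time. We also obtain list recovery up to capacity with constant output list size.
\end{abstract}

\section{Introduction}

An error-correcting code protects data by keeping its codewords far apart. When the noise is too heavy for the transmitted codeword to be identified, one can still hope to narrow it down to a few candidates. This is the aim of list decoding~\cite{Eli57}. List recovery extends it to inputs that offer several symbols at each position.

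A code $\cC\subseteq\F_q^n$ is $(\rho,L)$ list decodable if each Hamming ball of radius $\rho n$ holds at most $L$ codewords. For rate $R$ and fixed $L$, the generalized Singleton bound of Shangguan and Tamo~\cite{ST23} says that
\[
\rho\le\frac{L}{L+1}(1-R)+o(1).
\]
As $L$ grows, the right hand side tends to the list decoding capacity $1-R$.

Reed--Solomon (RS) codes approach this bound when their evaluation points are chosen at random~\cite{BGM23,GZ23,AGL24a}, and so do randomly punctured AG codes~\cite{BDGZ24}. The proofs take a union bound over exponentially many agreement patterns, so they neither exhibit good points nor give an efficient test for them. The survey of Kumar and Ron-Zewi~\cite{KR26} singles out, as a major open problem, the task of finding explicit evaluation points with this property together with an efficient decoder. Decoders up to capacity have since been found in large characteristic~\cite{BCP26,Jer26,HKS26}, but their list size bound is a polynomial in $n$. The question of explicit points with the optimal list size remained.

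In this work, we give such points over fields of polynomial size. Take a subfield $\F_{q_0}$, a subset $B\subseteq\F_{q_0}$, and elements $\theta_1,\dots,\theta_r$ whose degrees over $\F_{q_0}$ are distinct primes. The evaluation set is
\[
(\theta_1+B)\cup\dots\cup(\theta_r+B).
\]
The number $r$ and the primes depend only on $L$ and the slack $\eps$, apart from avoiding the characteristic. Our analysis applies to any function field, and hence also gives explicit AG codes over a constant alphabet.

\subsection{Background on Reed--Solomon Codes and One-Point AG Codes}

The Guruswami--Sudan algorithm~\cite{GS99} decodes every RS code up to the Johnson radius $1-\sqrt R$. In small characteristic, some RS codes have superpolynomial lists well below capacity~\cite{BKR10}, so the evaluation set matters. Brakensiek, Gopi and Makam~\cite{BGM23} proved that generic points attain the generalized Singleton bound. With a slack $\eps$, Guo and Zhang~\cite{GZ23} reduced the field size for random points to $O(n^2)$, and Alrabiah, Guruswami and Li~\cite{AGL24a} reduced it to $O(n)$. Some slack is necessary over such fields, since for $L\ge2$ the alphabet must have size $2^{\Omega_{L,R}(1/\eps)}$~\cite{AGL24b}.

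Earlier explicit evaluation sets attain the bound exactly, and their fields are very large. The constructions in~\cite{ST23,Rot22,BDG24} have at least doubly exponential field size at constant rate. Chatterjee et al.~\cite{CGG26} recently gave deterministic constructions beyond the Johnson radius. As reported in~\cite{BCP26}, these meet the generalized Singleton bound for a particular constant list size, over an alphabet of super-exponential size.

In a different direction, Brakensiek et al.~\cite{BCP26} and Jeronimo~\cite{Jer26} decode RS codes over prime fields up to capacity on arbitrary evaluation sets, with list size $n^{O_{R,\eps}(1)}$. Harsha, Kumar and Saptharishi~\cite{HKS26} present these results for fields of large characteristic.

Explicit codes near the generalized Singleton bound are known outside the class of plain evaluation codes. Chen and Zhang~\cite{CZ25} obtain them from folded RS and multiplicity codes, and Jeronimo et al.~\cite{JMST25} obtain them from expander graphs. The symbols of these codes are vectors, and the codes are linear only over a smaller field. For unfolded AG codes, the result of~\cite{BDGZ24} needs random puncturing.

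\subsection{Local Coordinate-Wise Linear Properties}

A violation of list decodability consists of $b=L+1$ codewords that are forced to agree in a prescribed way at each coordinate. Extending~\cite{MRRSW20}, Levi, Mosheiff and Shagrithaya~\cite{LMS25} record such a pattern as a profile $\V=(V_1,\dots,V_n)$ of subspaces of $\F_q^b$. They determine the rate $R_\V$ at which random linear codes begin to contain the profile, and they compare random RS codes with this benchmark. The explicit codes known to match these thresholds are folded or expander based~\cite{BCDZ25a,JS25}.

Our starting point is the work of Yuan and Zhu~\cite{YZ26}, who establish both sides of the threshold for random one-point AG codes. They study subspaces of $F^b$, where $F$ is the function field. They bound the total loss of rank under evaluation by counting zeros of a determinant with multiplicity, and they turn a subspace of $F^b$ into a subspace of $\F_q^b$ by reduction at $P_\infty$. They use the rank bound to show that a random place is rarely bad. We use it to show that few Galois orbits are bad.

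\subsection{Our Contributions}

We first state the result on list decoding.

\paragraph{Informal theorem (Corollary~\ref{cor:gsb}).}
Fix $L\ge1$ and $0<\eps<1$. The following codes can be constructed in deterministic polynomial time, and each of them is
\[
\Bigl(\tfrac{L}{L+1}(1-R-\eps),\,L\Bigr)\text{ average weight list decodable},
\]
where $R$ is its rate.
\begin{enumerate}
\item RS codes of every large length $n$ and every dimension, over $\F_{q_0^\nu}$. Here $q_0$ is any prime power with $n\le q_0\le n^{O(1)}$, and $\nu\le 2^{O((L/\eps)(L+\log(1/\eps)))}$.
\item One-point AG codes of infinitely many lengths and every rate up to $1-\eps$, over a field of any prescribed characteristic whose size does not depend on $n$.
\end{enumerate}

The same families, with suitable constants, match random linear codes on a wider class of properties.

\paragraph{Informal theorem (Theorem~\ref{thm:main} and Corollary~\ref{cor:threshold}).}
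Fix $b$, $T$ and $\eps>0$. There are explicit RS codes over fields of polynomial size, and explicit one-point AG codes over fields of constant size, with the following property. For every $b$-local profile $\V$ made of at most $T$ distinct subspaces, all defined over $\F_{q_0}$,
\[
\begin{cases}
\cC\text{ does not contain }\V,& R\le R_\V-\eps,\\
\cC\text{ contains }\V,& R\ge R_\V+\eps.
\end{cases}
\]

\paragraph{Technical overview.}
We split the evaluation points into $r$ layers of size at most $t\approx n/r$. Points in layer $j$ have prime degree $p_j\ge T$ over $\F_{q_0}$. The Galois group of $\F_q/\F_{q_0}$ is then generated by elements $\sigma_1,\dots,\sigma_r$, where $\sigma_j$ moves only layer $j$. Each generator thus disturbs few points, while the whole group gives every point a long orbit.

A simple case shows how the two facts interact. Suppose that a rational function $f$ of degree $m\ge1$ takes values in $\{0,1,\infty\}$ at more than $2m+t$ of our points. Then $f$ and $\sigma_jf$ agree at more than $2m$ points, so they are equal. This holds for every $j$, and therefore $f$ has coefficients in $\F_{q_0}$. Its value at a point is now repeated at all conjugates of that point. If every $p_j\ge3$, this puts more than $6m$ points into three fibres of size at most $m$, which is impossible.

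\emph{Below the threshold.}
For a general profile, an individual solution need not be Galois invariant. We look for an invariant subspace instead. To each subspace $U\subseteq F^b$ we attach a cost, namely its height plus the number of conditions that the profile imposes on it. This cost is submodular, and $\sigma_j$ preserves all of it except the contribution of one layer. After subtracting $m\dim U$ and a small quadratic term, the largest minimizer is invariant (Lemma~\ref{lem:descent}).

For an invariant subspace, any loss of rank is repeated along a full orbit. The determinant bound then shows that all the losses at the evaluation points together are at most the height. Reduction at $P_\infty$ produces a subspace of $\F_q^b$ of no greater cost (Lemma~\ref{lem:reduction}), and such subspaces are exactly what defines $R_\V$.

\emph{Above the threshold.}
Here we follow~\cite{YZ26}. The previous argument, applied to smaller one-point subcodes, bounds the dimension of the solutions having two equal columns. These solutions then cannot cover the full solution space.

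\emph{Earlier ideas.}
Evaluation points of distinct prime degrees were used by Tamo, Ye and Barg~\cite{TYB17} for repairing RS codes. Frobenius conjugates of the message appear in the decoder of Guruswami and Xing~\cite{GX13}. Submodularity of heights, and the resulting invariance of canonical subspaces, belong to Harder--Narasimhan theory~\cite{HN75,Gra84}. What we add is that this invariance survives a change of one layer, and that it can take the place of randomness.

\paragraph{Consequences.}
At radius $1-R-\eps$ we obtain list size $\lfloor(1-R)/\eps\rfloor$, which is within one of the lower bound. In large characteristic, the decoder of~\cite{BCP26,HKS26} outputs this list in polynomial time. This answers both parts of the question in~\cite{KR26}. We also obtain list recovery up to capacity with constant output list size. Section~\ref{subsec:applications} contains these statements.

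Our fields are much larger than those needed for random points, and they are never prime. Explicit evaluation sets with the optimal list size over fields of linear size, or over prime fields of polynomial size, are not obtained here.

\section{Preliminaries}

\subsection{General notation}

We write $[n]=\{1,\dots,n\}$ and $(x)_+=\max\{x,0\}$, and $\wt$ denotes Hamming weight. Logarithms are in base $2$. Shannon entropy is denoted by $H$ and the binary entropy function by $H_2$. The dimension of a subspace of $F^b$ is taken over the function field $F$, and all other dimensions are taken over $\F_q$. For $V\subseteq\F_q^b$, its $F$-span in $F^b$ is written $FV$.

\subsection{Function fields and layered one-point AG codes}

We use standard facts on function fields from~\cite{Sti09}. Let $p_1,\dots,p_r$ be distinct primes, let $\nu=p_1\cdots p_r$, and let $q=q_0^\nu$. Let $F_0$ be a function field of genus $\g$ with full constant field $\F_{q_0}$ and a rational place $P_\infty$. The constant field extension $F=\F_qF_0$ also has genus $\g$. The place $P_\infty$ extends uniquely to a rational place of $F$, for which we keep the same name.

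The group $\Gamma=\mathrm{Gal}(F/F_0)\cong\mathrm{Gal}(\F_q/\F_{q_0})$ is cyclic of order $\nu$. Fix elements $\sigma_j\in\Gamma$ of order $p_j$; together they generate $\Gamma$. A place of $F_0$ of degree $p_j$ has $p_j$ extensions to $F$. These are rational and form one $\Gamma$-orbit, so each is fixed by every $\sigma_{j'}$ with $j'\ne j$.

Let $v_P$ and $\cO_P$ be the valuation and the local ring of a place $P$ of $F$. For $\sigma\in\Gamma$,
\begin{equation}\label{eq:action}
v_{\sigma P}(\sigma f)=v_P(f),\qquad(\sigma f)(\sigma P)=\sigma(f(P)),
\end{equation}
where the second identity is for rational $P$ and $f\in\cO_P$. The group acts on vectors coordinatewise. A subspace of $\F_q^b$ is \emph{defined over $\F_{q_0}$} if it has a basis in $\F_{q_0}^b$. By uniqueness of the reduced echelon form, this holds exactly when the subspace is $\Gamma$-invariant.

Let $\cL(mP_\infty)$ be the Riemann--Roch space in $F$, and let $k$ be its dimension. For $m\ge0$,
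\begin{equation}\label{eq:RR}
m+1-\g\le k\le m+1.
\end{equation}

\begin{defn}\label{def:layered}
A tuple $(P_1,\dots,P_n)$ of places of $F$ is \emph{$(t,T)$-layered} if the following hold.
\begin{enumerate}
\item The $P_i$ lie over $n$ distinct places of $F_0$.
\item There is a partition $[n]=I_1\cup\dots\cup I_r$ with $|I_j|\le t$ such that, for $i\in I_j$, the place below $P_i$ has degree $p_j$.
\item Every $p_j$ is at least $T$.
\end{enumerate}
For $0\le m<n$, the associated \emph{$(t,T)$-layered code} is the one-point AG code
\[
\cC=\{(f(P_1),\dots,f(P_n)):f\in\cL(mP_\infty)\}\subseteq\F_q^n.
\]
\end{defn}

Evaluation is injective because $m<n$, so the rate is $R=k/n$. When $F_0=\F_{q_0}(x)$ and $P_\infty$ is the pole of $x$, this is the RS code of dimension $m+1$.

\begin{lemma}[Garcia--Stichtenoth tower~\cite{GS96,SAKSD01}]\label{lem:tower}
Let $\kappa$ be a prime power. For each $s\ge1$ there is an extension $E_s$ of $\F_{\kappa^2}(x)$ of degree $\kappa^{s-1}$ and genus at most $\kappa^s$ with the following properties. The pole of $x$ is totally ramified, with extension $Q_\infty$. Each place $x=\beta$ with $\beta\in\F_{\kappa^2}$ and $\beta^\kappa+\beta\ne0$ splits completely. For fixed $\kappa$ and any $\mu<\kappa^s(\kappa-1)$, the values of a basis of $\cL(\mu Q_\infty)$ at all places above these $\beta$ can be computed in time polynomial in $\kappa^s$.
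\end{lemma}

\subsection{Average Weight List-Decodability and List-Recoverability}

\begin{defn}
A code $\cC\subseteq\F_q^n$ is \emph{$(\rho,\ell,L)$ average weight list recoverable} if, for all sets $Z_1,\dots,Z_n\subseteq\F_q$ of size at most $\ell$ and all distinct $\mathbf x_1,\dots,\mathbf x_{L+1}\in\cC$,
\[
\frac1{L+1}\sum_{a=1}^{L+1}\bigl|\{i\in[n]:\mathbf x_{a,i}\notin Z_i\}\bigr|>\rho n.
\]
For $\ell=1$ we call the code \emph{$(\rho,L)$ average weight list decodable}.
\end{defn}

These properties imply their ordinary versions, in which the maximum over $a$ replaces the average. Each of the next two results is used in one corollary only.

\begin{thm}[Discrete Brascamp--Lieb inequality~\cite{CDKSY24,BCDZ25b}]\label{thm:BL}
Let $Z$ be a finite dimensional $\F_q$-vector space, let $\pi_1,\dots,\pi_n$ be linear maps on $Z$, and let $s_1,\dots,s_n\ge0$. Suppose that $\dim Y\le\sum_is_i\dim\pi_i(Y)$ for all subspaces $Y\subseteq Z$. Then $H(X)\le\sum_is_iH(\pi_i(X))$ for every random variable $X$ with values in $Z$.
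\end{thm}

\begin{thm}[\cite{BCP26}; see~\cite{HKS26} for non-prime fields]\label{thm:decoder}
Fix $R_0,\eps>0$ and let $n$ be sufficiently large. An RS code of length $n$ and dimension $k\ge R_0n$, over a field $\F_q$ of characteristic greater than $n$, can be list decoded from a $1-k/n-\eps$ fraction of errors in time $q^{O_{R_0,\eps}(1)}$.
\end{thm}

\subsection{Local Coordinate-Wise Linear Properties}

A \emph{$b$-local profile} is a sequence $\V=(V_1,\dots,V_n)$ of subspaces of $\F_q^b$. A code \emph{contains} $\V$ if some $n\times b$ matrix has pairwise distinct codewords as columns and has its $i$-th row in $V_i$ for all $i$. A family $\mathcal F$ of profiles defines the \emph{$b$-LCL property} $\cP$ of containing some member of $\mathcal F$. We say that $f\in\cL(mP_\infty)^b$ \emph{satisfies} $\V$ if $f(P_i)\in V_i$ for all $i$. A layered code thus contains $\V$ exactly when a tuple of pairwise distinct functions satisfies $\V$.

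\begin{defn}
A profile is \emph{$T$-simple} if all the $V_i$ are defined over $\F_{q_0}$ and at most $T$ distinct subspaces occur among them.
\end{defn}

The profiles for list decoding and list recovery only prescribe equalities between coordinates. They are therefore $T$-simple with $T$ depending on $b$ alone.

\section{LCL Thresholds of Random Linear Codes}

Fix a $b$-local profile $\V$. For a subspace $W\subseteq\F_q^b$ and a real number $\lambda$, put
\[
c_i(W)=\dim W-\dim(W\cap V_i),\qquad c(W)=\sum_{i=1}^nc_i(W),\qquad\Phi_\lambda(W)=\lambda\dim W-c(W).
\]
The potential $\Phi(\V,W,R)$ of~\cite{LMS25} is $\Phi_{Rn}(W)$. Since $c_i(W)$ is the dimension of the image of $W$ in $\F_q^b/V_i$, we have
\begin{equation}\label{eq:lipschitz}
0\le c_i(W')-c_i(W)\le\dim W'-\dim W\qquad\text{for }W\subseteq W'.
\end{equation}
For $b\ge2$, let $\Dist$ be the set of subspaces of $\F_q^b$ that lie in none of the hyperplanes $x_u=x_v$, $u\ne v$. The threshold rates are
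\[
R_\V=\min_{U\in\Dist}\ \max_{W\subsetneq U}\ \frac{c(U)-c(W)}{n(\dim U-\dim W)},\qquad R_\cP=\min_{\V\in\mathcal F}R_\V.
\]
The following theorem explains their meaning. Our proofs do not rely on it.

\begin{thm}[Theorem~4.4~\cite{LMS25}]
A random linear code of rate $R$ has property $\cP$ with probability at least $1-q^{-\eps n+b^2}$ if $R\ge R_\cP+\eps$, and with probability at most $|\mathcal F|q^{-\eps n+b^2}$ if $R\le R_\cP-\eps$.
\end{thm}

We will need a canonical maximizer of the potential; compare~\cite[Lemma~4.5]{LMS25}.

\begin{lemma}\label{lem:maximizer}
For every real $\lambda$, the function $\Phi_\lambda$ has a maximizer $W_\lambda$ that contains all other maximizers. Moreover:
\begin{enumerate}
\item If all $V_i$ are defined over $\F_{q_0}$, then so is $W_\lambda$.
\item For $b\ge2$, we have $W_\lambda\in\Dist$ if and only if $\lambda\ge nR_\V$.
\end{enumerate}
\end{lemma}

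\begin{proof}
The inclusion $(W\cap V_i)+(W'\cap V_i)\subseteq(W+W')\cap V_i$ gives
\begin{equation}\label{eq:supermod}
\Phi_\lambda(W+W')+\Phi_\lambda(W\cap W')\ge\Phi_\lambda(W)+\Phi_\lambda(W').
\end{equation}
A sum of maximizers is therefore a maximizer, and $W_\lambda$ exists. If the $V_i$ are $\Gamma$-invariant, then $\Gamma$ preserves $\Phi_\lambda$ and hence $W_\lambda$. This proves the first claim.

If $W_\lambda\in\Dist$, then taking $U=W_\lambda$ in the definition of $R_\V$ gives $nR_\V\le\lambda$. Conversely, suppose that $nR_\V\le\lambda$, and let $U\in\Dist$ attain the minimum in that definition. Then $\Phi_\lambda(U)\ge\Phi_\lambda(U\cap W_\lambda)$. By~\eqref{eq:supermod}, $U+W_\lambda$ is a maximizer. Hence $U\subseteq W_\lambda$, and $W_\lambda\in\Dist$.
\end{proof}

\section{Explicit Layered Codes and Dimension Estimates}

This section constructs layered tuples and then proves the facts about subspaces of $F^b$ that Section~\ref{sec:threshold} requires.

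\subsection{Two constructions}

Fix integers $r\ge1$ and $T\ge2$, and a characteristic $p$. Let $p_1,\dots,p_r$ be the $r$ smallest primes that are at least $T$ and different from $p$. Chebyshev's estimate gives $p_j=O((T+r)\log(T+r))$, and so
\begin{equation}\label{eq:nu}
\log\nu=O(r\log(T+r))
\end{equation}
with an absolute implied constant.

\begin{prop}\label{prop:RS}
Let $q_0$ be a power of $p$, let $r\le n\le q_0$, and put $t=\lceil n/r\rceil$. Choose $B\subseteq\F_{q_0}$ of size $t$, and choose $\theta_j\in\F_{q_0^{p_j}}\setminus\F_{q_0}$ for each $j$. Then any $n$ points of $\bigcup_j(\theta_j+B)$ give a $(t,T)$-layered tuple of places of $\F_q(x)$. Such points can be found deterministically in time polynomial in $q$.
\end{prop}

\begin{proof}
Since $p_j$ is prime, every element of $\theta_j+B$ has degree $p_j$ over $\F_{q_0}$. In particular, points from different translates are not conjugate. If $\theta_j+\beta$ and $\theta_j+\beta'$ are conjugate, then comparing their traces gives $p_j(\beta-\beta')=0$. As $p_j\ne p$, we get $\beta=\beta'$. The $rt\ge n$ points thus have distinct minimal polynomials. The field $\F_q$ and the $\theta_j$ can be found by exhaustive search.
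\end{proof}

For a constant alphabet, we need many places of each degree $p_j$ compared with the genus. We obtain them from a Kummer cover of the tower in Lemma~\ref{lem:tower}. Composita have been used to prescribe degrees of places in~\cite{HST13}.

\begin{prop}\label{prop:AG}
Let $\kappa$ be the smallest power of $p$ with $\kappa\equiv1\pmod\nu$ and $\kappa\ge16\nu$, and let $q_0=\kappa^2$. For $s\ge1$, put $t=\lfloor\kappa^{s+1}/4\rfloor$ and $n=rt$. There is a function field $F_0/\F_{q_0}$ of genus $\g\le t$ for which $F$ has a $(t,T)$-layered tuple of length $n$. Generator matrices of the associated codes can be computed deterministically in time polynomial in $n$. The alphabet size $q=\kappa^{2\nu}$ is at most $p^{O(\nu^2)}$.
\end{prop}

\begin{proof}
As $p\nmid\nu$, the number $\kappa$ exists and is at most $16\nu p^\nu$. This gives the bound on $q$. Fix $\beta_0\in\F_{q_0}$ with $\beta_0^\kappa+\beta_0\ne0$, and set
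\[
F_0=E_s(z),\qquad z^\nu=x-\beta_0.
\]
In $E_s$, the function $x-\beta_0$ has $\kappa^{s-1}$ simple zeros and a single pole, whose order $\kappa^{s-1}$ is coprime to $\nu$. Also, $\F_{q_0}$ contains the $\nu$-th roots of unity. So $F_0/E_s$ is a Kummer extension of degree $\nu$, totally ramified at these $\kappa^{s-1}+1$ places and unramified elsewhere. Its full constant field is $\F_{q_0}$, and the place $P_\infty$ above $Q_\infty$ is rational. The Hurwitz formula gives
\[
2\g-2=\nu(2\g(E_s)-2)+(\nu-1)(\kappa^{s-1}+1).
\]
Hence $\g\le2\nu\kappa^s\le\kappa^{s+1}/8\le t$.

The group $\F_{q_0}^\times/(\F_{q_0}^\times)^\nu$ is cyclic of order $\nu$. Suppose that $\beta^\kappa+\beta\ne0$ and that the class of $\beta-\beta_0$ has order $p_j$ in this group. Then $Z^\nu-(\beta-\beta_0)$ is a product of $\nu/p_j$ distinct irreducible polynomials of degree $p_j$. Each of the $\kappa^{s-1}$ places of $E_s$ above $x=\beta$ therefore lies below $\nu/p_j$ places of degree $p_j$. There are at least $(p_j-1)(\kappa^2-1)/\nu-\kappa$ such $\beta$. The resulting number of places of degree $p_j$ is at least
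\[
\kappa^{s-1}\Bigl(\Bigl(1-\frac1{p_j}\Bigr)(\kappa^2-1)-\frac{\kappa\nu}{p_j}\Bigr)\ge\frac{\kappa^{s-1}}2(\kappa^2-1-\kappa\nu)\ge t.
\]
For each $j$, select $t$ of them and one extension of each to $F$. This is the required tuple.

It remains to compute the code. The polynomial $Z^\nu-(x-\beta_0)$ is Eisenstein at the zeros of $x-\beta_0$, and its discriminant is a unit at every other place except $Q_\infty$. So $1,z,\dots,z^{\nu-1}$ is an integral basis away from $Q_\infty$. The pole orders $a\kappa^{s-1}$ of the $z^a$ are distinct modulo $\nu$. Consequently, in $F_0$,
\[
\cL(mP_\infty)=\bigoplus_{a=0}^{\nu-1}z^a\,\cL\Bigl(\Bigl\lfloor\frac{m-a\kappa^{s-1}}{\nu}\Bigr\rfloor Q_\infty\Bigr),
\]
and a basis of this space remains a basis after extending constants. Each $P_i$ is specified by a split place of $E_s$ and a value of $z$ in $\F_q$. Since $m/\nu<t<\kappa^s(\kappa-1)$, Lemma~\ref{lem:tower} supplies all the required evaluations.
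\end{proof}

We call the codes from these two propositions the \emph{explicit codes with parameters $(r,T)$}. As $m$ varies, they take every dimension from $1$ to $n-\g$. In both cases $t,\g\le2n/r$, so for every $b\ge1$,
\begin{equation}\label{eq:slack}
\g+\frac{(b-1)t}2\le\frac{(b+1)n}r.
\end{equation}

\subsection{Heights and specialization}

Fix distinct rational places $P_1,\dots,P_n\ne P_\infty$ and a $b$-local profile $\V$. Let $U\subseteq F^b$ be an $F$-subspace of dimension $d$. For every place $P$, the module $U\cap\cO_P^b$ is free of rank $d$. It is a direct summand of $\cO_P^b$, because the quotient is torsion free. For rational $P$, its reduction
\[
U(P)=\{f(P):f\in U\cap\cO_P^b\}\subseteq\F_q^b
\]
therefore has dimension $d$. If $U\subseteq U'$, then $U(P)\subseteq U'(P)$.

For $I\subseteq[n]$, define
\[
\Lambda_P^I=\begin{cases}\{f\in\cO_P^b:f(P)\in V_i\},&P=P_i\text{ with }i\in I,\\ \cO_P^b,&\text{otherwise.}\end{cases}
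\]
Given an $F$-basis $\mathbf u$ of $U$, express it in an $\cO_P$-basis of $U\cap\Lambda_P^I$, and let $w_P^I(\mathbf u)$ be the valuation at $P$ of the determinant of the coefficient matrix. This does not depend on the $\cO_P$-basis. When $\Lambda_P^I=\cO_P^b$, it is the least valuation of a $d\times d$ minor of $\mathbf u$, so it vanishes for almost all $P$.

\begin{defn}
The \emph{cost} of $U$ on $I$ is
\[
\delta_I(U)=-\sum_Pw_P^I(\mathbf u)\deg P,
\]
with $\delta_I(\{0\})=0$. We write $\delta=\delta_{[n]}$, and we call $h=\delta_\emptyset$ the \emph{height}.
\end{defn}

The cost does not depend on $\mathbf u$, since principal divisors have degree zero.

\begin{lemma}\label{lem:cost}
Let $U,U'\subseteq F^b$ be $F$-subspaces and let $I\subseteq[n]$.
\begin{enumerate}
\item $\delta_I(U)=h(U)+\sum_{i\in I}c_i(U(P_i))$.
\item $\delta_I(U+U')+\delta_I(U\cap U')\le\delta_I(U)+\delta_I(U')$.
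\item If $\sigma\in\Gamma$ fixes $P_i$ and $V_i$ for all $i\in I$, then $\delta_I(\sigma U)=\delta_I(U)$.
\item If a nonzero $f\in\cL(mP_\infty)^b$ satisfies $\V$, then $\delta(Ff)\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, let $P=P_i$ with $i\in I$, and put $e=c_i(U(P))$. Choose a basis of $U\cap\cO_P^b$ whose last $\dim U-e$ vectors reduce to a basis of $U(P)\cap V_i$. Multiplying the first $e$ vectors by a local parameter gives a basis of $U\cap\Lambda_P^I$. Hence $w_P^I(\mathbf u)=w_P^\emptyset(\mathbf u)-e$, and the claim follows.

For the second, choose bases $\mathbf u_0$, $(\mathbf u_0,\mathbf u_1)$ and $(\mathbf u_0,\mathbf u_2)$ of $U\cap U'$, $U$ and $U'$. Then $(\mathbf u_0,\mathbf u_1,\mathbf u_2)$ is a basis of $U+U'$. Fix $P$. The intersections of the first three spaces with $\Lambda_P^I$ have $\cO_P$-bases of the form $\mathbf y_0$, $(\mathbf y_0,\mathbf y_1)$ and $(\mathbf y_0,\mathbf y_2)$, because the relevant quotients are torsion free. The matrix expressing the $\mathbf u$'s in the $\mathbf y$'s is block triangular. Let $a_0,a_1,a_2$ be the valuations of the determinants of its diagonal blocks. Then
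\[
w_P^I(\mathbf u_0)=a_0,\qquad w_P^I(\mathbf u_0,\mathbf u_1)=a_0+a_1,\qquad w_P^I(\mathbf u_0,\mathbf u_2)=a_0+a_2.
\]
The vectors $(\mathbf y_0,\mathbf y_1,\mathbf y_2)$ form an $F$-basis of $U+U'$ and lie in $\Lambda_P^I$. Hence $w_P^I(\mathbf u_0,\mathbf u_1,\mathbf u_2)\ge a_0+a_1+a_2$, and so
\[
w_P^I(\mathbf u_0,\mathbf u_1,\mathbf u_2)+w_P^I(\mathbf u_0)\ge w_P^I(\mathbf u_0,\mathbf u_1)+w_P^I(\mathbf u_0,\mathbf u_2).
\]
Now multiply by $-\deg P$ and sum over $P$.

In the third claim, \eqref{eq:action} shows that $\sigma\Lambda_P^I=\Lambda_{\sigma P}^I$ for every $P$. Thus $w_{\sigma P}^I(\sigma\mathbf u)=w_P^I(\mathbf u)$, while $\deg\sigma P=\deg P$.

In the last claim, $f\in\Lambda_P^{[n]}$ for all $P\ne P_\infty$. So $w_P^{[n]}(f)\ge0$ at these places, and $w_{P_\infty}^{[n]}(f)\ge-m$.
\end{proof}

The next lemma is the determinant argument of~\cite[Lemma~4.4]{YZ26}, with the height in place of a bound on pole orders.

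\begin{lemma}\label{lem:specialization}
Let $U\subseteq F^b$ and $V\subseteq\F_q^b$ be subspaces. For a rational place $P$, put
\[
e_V(P)=\dim(U(P)\cap V)-\dim(U\cap FV).
\]
Then $e_V(P)\ge0$, and $\sum_Pe_V(P)\le h(U)$, where the sum is over all rational places of $F$. In particular, $h(U)\ge0$.
\end{lemma}

\begin{proof}
We may assume $d=\dim U\ge1$. A change of coordinates in $\mathrm{GL}_b(\F_q)$ preserves each $\cO_P^b$, and hence the height. So we may also assume that $V$ is defined by $x_1=\dots=x_a=0$.

Write a basis $\mathbf u$ of $U$ as the columns of a $b\times d$ matrix. Its first $a$ rows have rank $\rho=d-\dim(U\cap FV)$. Select $\rho$ independent rows among them and complete these to $d$ independent rows. Let $\Delta\ne0$ be the corresponding minor.

For each place $P$, let the columns of $M_P$ be a basis of $U\cap\cO_P^b$, and let $\Delta_P\in\cO_P$ be the minor of $M_P$ on the selected rows. Then $v_P(\Delta_P)=v_P(\Delta)-w_P^\emptyset(\mathbf u)$, which gives
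\[
\sum_Pv_P(\Delta_P)\deg P=h(U).
\]
Every term of this sum is nonnegative.

Now let $P$ be rational. The first $a$ rows of $M_P$ have rank $\rho$, and their reductions at $P$ have rank $d-\dim(U(P)\cap V)=\rho-e_V(P)$. Reduction cannot increase rank, so $e_V(P)\ge0$. Since $\rho$ of the selected rows are among the first $a$, the selected $d\times d$ matrix has corank at least $e_V(P)$ after reduction. Its Smith normal form over $\cO_P$ shows that $v_P(\Delta_P)\ge e_V(P)$.
\end{proof}

\section{Rate thresholds for layered one-point AG codes}\label{sec:threshold}

We can now state the threshold theorem. It involves no probability, so a single code satisfies it for all $T$-simple profiles at once.

\begin{thm}\label{thm:main}
Let $b\ge2$ and $q>\binom b2$. Let $\cC$ be a $(t,T)$-layered code of rate $R$, and let $\V$ be a $T$-simple $b$-local profile. Put
\[
\tau=\frac{(b-1)t}2,\qquad\gamma=\frac{\g+\tau}n.
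\]
\begin{enumerate}
\item \textbf{Below the threshold.} If $R\le R_\V-\gamma$, then $\cC$ does not contain $\V$.
\item \textbf{Above the threshold.} If $R>R_\V+(b-1)\gamma$, then $\cC$ contains $\V$.
\end{enumerate}
\end{thm}

The two parts are proved in Sections~\ref{subsec:below} and~\ref{subsec:above}. Throughout, $(P_1,\dots,P_n)$ is $(t,T)$-layered and $\V$ is $T$-simple. The auxiliary statements hold for all $b\ge1$ and $m\ge0$, with no condition on $q$.

\subsection{Below the random linear codes threshold}\label{subsec:below}

The first step turns a single solution into a Galois invariant subspace of small cost.

\begin{lemma}\label{lem:descent}
Suppose that a nonzero $f\in\cL(mP_\infty)^b$ satisfies $\V$. Then there is a nonzero $\Gamma$-invariant subspace $U\subseteq F^b$ with $\delta(U)\le(m+\tau)\dim U$.
\end{lemma}

\begin{proof}
For an $F$-subspace $U\subseteq F^b$, define
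\[
\Theta(U)=\delta(U)-m\dim U-t\binom{\dim U}2.
\]
This function is integer valued. It is bounded below, because $\delta\ge0$ by Lemmas~\ref{lem:cost}(1) and~\ref{lem:specialization}. Among its minimizers, choose $U$ of the largest dimension $d$. Lemma~\ref{lem:cost}(4) gives $\Theta(Ff)\le0=\Theta(\{0\})$. Hence $d\ge1$ and $\Theta(U)\le0$, so
\[
\delta(U)\le md+t\binom d2\le(m+\tau)d.
\]

It remains to show that $\sigma_jU=U$ for every $j$. Put $U'=\sigma_jU$ and $I=[n]\setminus I_j$. Define $s\ge0$ by $\dim(U+U')=d+s$, so that $\dim(U\cap U')=d-s$. The automorphism $\sigma_j$ fixes $P_i$ and $V_i$ for all $i\in I$. Parts~(2) and~(3) of Lemma~\ref{lem:cost} therefore give
\[
\delta_I(U+U')+\delta_I(U\cap U')\le2\delta_I(U).
\]
For each of the at most $t$ indices $i\in I_j$, inequality~\eqref{eq:lipschitz} gives
\[
c_i\bigl((U+U')(P_i)\bigr)+c_i\bigl((U\cap U')(P_i)\bigr)\le2c_i(U(P_i))+s.
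\]
Adding these inequalities and using Lemma~\ref{lem:cost}(1), we obtain
\[
\delta(U+U')+\delta(U\cap U')\le2\delta(U)+ts.
\]
Since $\binom{d+s}2+\binom{d-s}2=2\binom d2+s^2$, it follows that
\[
\Theta(U+U')+\Theta(U\cap U')\le2\Theta(U)+t(s-s^2)\le2\Theta(U).
\]
Neither term on the left is smaller than $\Theta(U)$, so $U+U'$ is a minimizer. The maximality of $d$ forces $s=0$. Thus $U'=U$.
\end{proof}

The second step passes to a subspace over the constant field. As in~\cite[Lemma~4.8]{YZ26}, we do this by reduction at $P_\infty$.

\begin{lemma}\label{lem:reduction}
If $U\subseteq F^b$ is a $\Gamma$-invariant subspace, then $c(U(P_\infty))\le\delta(U)$.
\end{lemma}

\begin{proof}
Let $V$ be one of the subspaces in the profile. Both $U$ and $V$ are $\Gamma$-invariant, and $(\sigma U)(\sigma P)=\sigma(U(P))$ by~\eqref{eq:action}. So $e_V$ is constant on each $\Gamma$-orbit of rational places. The orbits of $P_1,\dots,P_n$ are disjoint, and each has at least $T$ elements. Lemma~\ref{lem:specialization} gives
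\[
T\sum_{i:\,V_i=V}e_V(P_i)\le h(U).
\]
Summing over the at most $T$ choices of $V$ yields $\sum_ie_{V_i}(P_i)\le h(U)$.

Write $\rho_i=\dim U-\dim(U\cap FV_i)$, so that $c_i(U(P))=\rho_i-e_{V_i}(P)$ for every rational $P$. By Lemma~\ref{lem:cost}(1),
\[
\delta(U)=h(U)+\sum_{i=1}^n\bigl(\rho_i-e_{V_i}(P_i)\bigr)\ge\sum_{i=1}^n\rho_i\ge\sum_{i=1}^nc_i(U(P_\infty)).\qedhere
\]
\end{proof}

Combining the two lemmas with the quotient argument of~\cite{LMS25} locates all solutions.

\begin{thm}\label{thm:location}
Let $\lambda\ge m+\tau$. Every $f\in\cL(mP_\infty)^b$ that satisfies $\V$ lies in $FW_\lambda$.
\end{thm}

\begin{proof}
Let $b'=b-\dim W_\lambda$; we may assume $b'\ge1$. By Lemma~\ref{lem:maximizer}(1), there is a surjective linear map $\varphi:\F_q^b\to\F_q^{b'}$ with kernel $W_\lambda$ whose matrix has entries in $\F_{q_0}$. The profile $\V'=(\varphi(V_1),\dots,\varphi(V_n))$ is $T$-simple, and $\varphi(f)\in\cL(mP_\infty)^{b'}$ satisfies it. Let $c'$ be the function $c$ for this profile.

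Take a nonzero subspace $Z\subseteq\F_q^{b'}$ and put $Y=\varphi^{-1}(Z)$. We have $Z\cap\varphi(V_i)=\varphi(Y\cap V_i)$, and this space has dimension $\dim(Y\cap V_i)-\dim(W_\lambda\cap V_i)$. Hence $c'(Z)=c(Y)-c(W_\lambda)$. Since $Y$ strictly contains the largest maximizer, $\Phi_\lambda(Y)<\Phi_\lambda(W_\lambda)$. This says that
\begin{equation}\label{eq:quotient}
c'(Z)>\lambda\dim Z.
\end{equation}

Suppose that $\varphi(f)\ne0$. Lemmas~\ref{lem:descent} and~\ref{lem:reduction}, applied to $\V'$, give a nonzero subspace $Z=U(P_\infty)$ with
\[
c'(Z)\le\Bigl(m+\frac{(b'-1)t}2\Bigr)\dim Z\le\lambda\dim Z.
\]
This contradicts~\eqref{eq:quotient}. Therefore $\varphi(f)=0$, that is, $f\in FW_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part~1]
Suppose that a tuple $f$ of pairwise distinct functions satisfies $\V$. By Theorem~\ref{thm:location}, $f\in FW_{m+\tau}$. So $W_{m+\tau}$ lies in no hyperplane $x_u=x_v$. Lemma~\ref{lem:maximizer}(2) and~\eqref{eq:RR} now give
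\[
nR_\V\le m+\tau<k+\g+\tau.
\]
Hence $R>R_\V-\gamma$.
\end{proof}

\subsection{Above the random linear codes threshold}\label{subsec:above}

We use the strategy of~\cite[Section~5.2]{YZ26}. For a subspace $W\subseteq\F_q^b$, let
\[
K_W=\{f\in\cL(mP_\infty)\otimes W:f\text{ satisfies }\V\},
\]
where $\cL(mP_\infty)\otimes W=\cL(mP_\infty)^b\cap FW$. The place $P_i$ imposes at most $c_i(W)$ linear conditions, so
\begin{equation}\label{eq:lower}
\dim K_W\ge k\dim W-c(W)=\Phi_k(W).
\end{equation}
Smaller one-point subcodes give an upper bound of the same shape.

\begin{lemma}\label{lem:dimension}
If $W$ is defined over $\F_{q_0}$, then $\dim K_W\le\max_{Y\subseteq W}\Phi_{m+1+\tau}(Y)$.
\end{lemma}

\begin{proof}
The case $W=\{0\}$ is clear. Otherwise, identify $W$ with $\F_q^{\dim W}$ through a basis over $\F_{q_0}$. The profile $(V_i\cap W)_i$ is then $T$-simple, and its potential is the restriction of $\Phi_\lambda$ to subspaces of $W$. Let $M(\lambda)$ be the maximum of this restriction, and let $Y_\lambda$ be its largest maximizer. Then $M(\lambda)\ge0$ and
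\[
M(\lambda+1)\ge\Phi_{\lambda+1}(Y_\lambda)=M(\lambda)+\dim Y_\lambda.
\]

For $-1\le\mu\le m$, put $K(\mu)=K_W\cap\cL(\mu P_\infty)^b$, so that $K(-1)=\{0\}$. For $\mu\ge0$, Theorem~\ref{thm:location} gives $K(\mu)\subseteq\cL(\mu P_\infty)\otimes Y_{\mu+\tau}$. The quotient $\cL(\mu P_\infty)/\cL((\mu-1)P_\infty)$ has dimension at most one. Therefore
\[
\dim K(\mu)-\dim K(\mu-1)\le\dim Y_{\mu+\tau}\le M(\mu+1+\tau)-M(\mu+\tau).
\]
Summing over $0\le\mu\le m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part~2]
Let $\lambda_0=nR_\V$ and $U=W_{\lambda_0}$. By Lemma~\ref{lem:maximizer}, $U$ belongs to $\Dist$ and is defined over $\F_{q_0}$. The hypothesis reads $k-\lambda_0>(b-1)(\g+\tau)$.

For $u<v$, the space $H_{u,v}=\{x\in U:x_u=x_v\}$ is a proper subspace of $U$ defined over $\F_{q_0}$. Let $Y\subseteq H_{u,v}$. Since $U$ maximizes $\Phi_{\lambda_0}$ and $\dim Y<\dim U$,
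\[
\Phi_k(Y)\le\Phi_k(U)-(k-\lambda_0).
\]
Also $\dim Y\le b-1$, and $0\le m+1+\tau-k\le\g+\tau$ by~\eqref{eq:RR}. Hence
\[
\Phi_{m+1+\tau}(Y)\le\Phi_k(Y)+(b-1)(\g+\tau)<\Phi_k(U).
\]
Lemma~\ref{lem:dimension} and~\eqref{eq:lower} show that $K_{H_{u,v}}$ is a proper subspace of $K_U$. Fewer than $q$ proper subspaces cannot cover an $\F_q$-vector space. So some $f\in K_U$ lies in none of the $K_{H_{u,v}}$. Its entries are pairwise distinct, and $\cC$ contains $\V$.
\end{proof}

\begin{rmk}
Some restriction on the profile is unavoidable for a fixed code. If an RS code has evaluation points $\alpha_1,\dots,\alpha_n$, let $V_i$ be the line spanned by $(1,\alpha_i)$. For $n\ge2$ this profile has $R_\V=1/2$, yet the code contains it already in dimension $2$.
\end{rmk}

\subsection{List-decoding and list-recovery consequences}\label{subsec:applications}

We now apply the results to the explicit codes of Propositions~\ref{prop:RS} and~\ref{prop:AG}. For the RS codes, $q_0$ may be taken to be the least power of $p$ that is at least $n$, or a prime in $(n,2n]$. For fixed $r$ and $T$, the field size is then polynomial in $n$.

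\begin{cor}[LCL thresholds of explicit codes]\label{cor:threshold}
Fix $b\ge2$, $T\ge b^2$ and $\eps>0$, and put $r=\lceil b^2/\eps\rceil$. Let $\cC$ be an explicit code with parameters $(r,T)$ and rate $R$. Let $\cP$ be a $b$-LCL property given by any nonempty family of $T$-simple profiles. Then $\cC\notin\cP$ if $R\le R_\cP-\eps$, and $\cC\in\cP$ if $R\ge R_\cP+\eps$.
\end{cor}

\begin{proof}
We have $q\ge2^T>\binom b2$, and~\eqref{eq:slack} gives $(b-1)\gamma\le(b^2-1)/r<\eps$. Apply Theorem~\ref{thm:main} to each profile in the family.
\end{proof}

For the decoding bounds we work directly from Theorem~\ref{thm:location}. It shows that the agreements among a few codewords can be realized inside a subspace design.

\begin{lemma}\label{lem:design}
Let $f_1,\dots,f_b\in\cL(mP_\infty)$ be distinct, and put $\lambda=m+(b-1)t/2$. For each $i$, let $S_i\subseteq[b]^2$ be a set of pairs $(a,a')$ with $f_a(P_i)=f_{a'}(P_i)$. Suppose that at most $T$ distinct sets occur among the $S_i$. Then there are distinct vectors $\xi_1,\dots,\xi_b$ in a finite dimensional $\F_q$-space $Z$ such that the subspaces $D_i=\mathrm{span}\{\xi_a-\xi_{a'}:(a,a')\in S_i\}$ satisfy
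\begin{equation}\label{eq:design}
\sum_{i=1}^n\dim(D_i\cap Y)\le\lambda\dim Y\qquad\text{for every subspace }Y\subseteq Z.
\end{equation}
\end{lemma}

\begin{proof}
Let $V_i=\{x\in\F_q^b:x_a=x_{a'}\text{ for all }(a,a')\in S_i\}$. This profile is $T$-simple, and $f=(f_1,\dots,f_b)$ satisfies it. Let $W=W_\lambda$, let $Z$ be the dual space of $W$, and let $\xi_a\in Z$ be the $a$-th coordinate functional. Theorem~\ref{thm:location} gives $f\in FW$. As the $f_a$ are distinct, so are the $\xi_a$.

The annihilator of $D_i$ in $W$ is $W\cap V_i$, so $c_i(W)=\dim D_i$. For $Y\subseteq Z$ with annihilator $Y^\perp\subseteq W$,
\[
c_i(Y^\perp)=\dim(Y+D_i)-\dim Y=\dim D_i-\dim(D_i\cap Y).
\]
The inequality $\Phi_\lambda(Y^\perp)\le\Phi_\lambda(W)$ is therefore the same as~\eqref{eq:design}.
\end{proof}

\begin{cor}[Average weight list decoding near the generalized Singleton bound]\label{cor:gsb}
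Fix $L\ge1$ and $0<\eps<1$, and put $r=\lceil3L/\eps\rceil$ and $T=2^{L+1}$. Every explicit code with parameters $(r,T)$ and rate $R$ is
\[
\Bigl(\tfrac L{L+1}(1-R-\eps),\,L\Bigr)\text{ average weight list decodable}.
\]
Here $\log\nu=O\bigl((L/\eps)(L+\log(1/\eps))\bigr)$. The field size is $q_0^\nu$ for the RS codes and at most $p^{O(\nu^2)}$ for the AG codes.
\end{cor}

\begin{proof}
The field sizes follow from~\eqref{eq:nu} and the two constructions. Put $b=L+1$. Let $f_1,\dots,f_b$ give distinct codewords $\mathbf x_1,\dots,\mathbf x_b$, let $\mathbf y\in\F_q^n$, and set $A_i=\{a:f_a(P_i)=y_i\}$. Apply Lemma~\ref{lem:design} with $S_i=A_i\times A_i$. We claim that every nonempty $J\subseteq[b]$ satisfies
\begin{equation}\label{eq:agreement}
\sum_{i=1}^n(|A_i\cap J|-1)_+\le\lambda(|J|-1).
\end{equation}
The proof is the partition argument of Chen and Zhang~\cite{CZ25}, by induction on $|J|$. The case $|J|=1$ is trivial.

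Suppose that $|J|\ge2$. Let $Y$ be the span of the differences $\xi_a-\xi_{a'}$ with $a,a'\in J$, and let $d=\dim Y\ge1$. Choose $a_0,\dots,a_d\in J$ with $\xi_{a_0},\dots,\xi_{a_d}$ affinely independent. Put $a\in J$ into $J_j$ if $j$ is the least index such that $\xi_a$ lies in the affine span of $\xi_{a_0},\dots,\xi_{a_j}$. This partitions $J$ into nonempty sets $J_0,\dots,J_d$. Vectors taken from different parts are affinely independent. So if $A_i$ meets $u_i$ parts, then $\dim(D_i\cap Y)\ge(u_i-1)_+$. Moreover,
\[
(|A_i\cap J|-1)_+=(u_i-1)_++\sum_{j=0}^d(|A_i\cap J_j|-1)_+.
\]
Sum over $i$, and use~\eqref{eq:design} and the induction hypothesis. The total is at most
\[
\lambda d+\lambda\sum_{j=0}^d(|J_j|-1)=\lambda(|J|-1),
\]
which proves~\eqref{eq:agreement}.

Taking $J=[b]$ gives $\sum_i|A_i|\le n+L\lambda$, and hence
\[
\sum_{a=1}^b\wt(\mathbf x_a-\mathbf y)=bn-\sum_{i=1}^n|A_i|\ge L(n-\lambda).
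\]
Finally, \eqref{eq:RR} and~\eqref{eq:slack} give $\lambda\le k-1+(L+2)n/r<(R+\eps)n$.
\end{proof}

\begin{cor}[Capacity with the optimal list size]\label{cor:capacity}
Fix $R,\eps>0$ with $R+\eps<1$, and put $L=\lfloor(1-R)/\eps\rfloor$. For all large $n$, one can construct in deterministic polynomial time an RS code of length $n$ and dimension $\lfloor Rn\rfloor$, over a field of size $n^{O_{R,\eps}(1)}$, that is $(1-R-\eps,L)$ list decodable. The characteristic can be any fixed prime. It can instead be taken larger than $n$, and then the list can be found in polynomial time.
\end{cor}

\begin{proof}
Since $L+1>(1-R)/\eps$, there is $0<\eps'<1$ with $\frac L{L+1}(1-R-\eps')\ge1-R-\eps$. Apply Corollary~\ref{cor:gsb} with slack $\eps'$. For the last statement, take $q_0$ to be a prime in $(n,2n]$. Run the algorithm of Theorem~\ref{thm:decoder}, and discard the codewords outside the given radius.
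\end{proof}

The generalized Singleton bound requires $L\ge(1-R)/\eps-1$ at this radius. So the list size above is optimal unless $(1-R)/\eps$ is an integer, and in that case it exceeds the optimum by at most one.

\begin{cor}[List-recoverability of explicit codes]\label{cor:recovery}
Fix $\ell\ge1$ and $R,\eps>0$ with $R+\eps<1$. Put
\[
L=\Bigl\lfloor\Bigl(\frac{3\ell}{R+\eps}\Bigr)^{2(R+\eps)/\eps}\Bigr\rfloor,\qquad r=\Bigl\lceil\frac{2(L+2)}\eps\Bigr\rceil,\qquad T=(L+1)^{L+1}.
\]
Every explicit code with parameters $(r,T)$ and rate at most $R$ is $(1-R-\eps,\ell,L)$ average weight list recoverable.
\end{cor}

\begin{proof}
We use the entropy method of~\cite{BCDZ25b}. Suppose that distinct $f_1,\dots,f_b$, where $b=L+1$, and sets $Z_1,\dots,Z_n$ violate the conclusion. Apply Lemma~\ref{lem:design} with $S_i=\{(a,a'):f_a(P_i)=f_{a'}(P_i)\}$. These are equivalence relations on $[b]$, so at most $T$ of them occur. By~\eqref{eq:RR} and~\eqref{eq:slack}, $\lambda\le(R+\eps/2)n$.

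Let $a$ be uniform in $[b]$ and let $X=\xi_a$, so that $H(X)=\log b$. Put $\alpha_i=\Pr[f_a(P_i)\in Z_i]$, and let $\alpha\ge R+\eps$ be the average of the $\alpha_i$. The coset $X+D_i$ is determined by $f_a(P_i)$. Hence
\[
H(X+D_i)\le H_2(\alpha_i)+\alpha_i\log\ell+(1-\alpha_i)\log b.
\]
By~\eqref{eq:design}, Theorem~\ref{thm:BL} applies to the maps $Z\to Z/D_i$ with all weights equal to $1/(n-\lambda)$. Together with the concavity of $H_2$, it gives
\[
\Bigl(1-\frac\lambda n\Bigr)\log b\le H_2(\alpha)+\alpha\log\ell+(1-\alpha)\log b.
\]
Using $H_2(\alpha)\le\alpha\log(3/\alpha)$, we conclude that
\[
\log b\le\frac{\alpha}{\alpha-R-\eps/2}\log\frac{3\ell}\alpha\le\frac{2(R+\eps)}\eps\log\frac{3\ell}{R+\eps}.
\]
This contradicts $b=L+1$.
\end{proof}

\end{document}
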